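\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremn}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{corollaryu}{Corollary}
\theoremstyle{definition}
\newtheorem*{definitionu}{Definition}
\newtheorem*{AssumptionStar}{Assumption $(\star)$}
\theoremstyle{remark}
\newtheorem*{remarku}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
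\newcommand{\fY}{\mathfrak Y}
\newcommand{\fq}{\mathfrak q}
\newcommand{\sK}{\mathsf K}
\newcommand{\et}{\mathrm{\acute{e}t}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Div}{div}

\title{Semistable reduction of K3 surfaces with unipotent monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue for K3 surfaces of Grothendieck's criterion for semistable reduction. A K3 surface over a discretely valued field of residue characteristic $p>0$ whose monodromy is unipotent and non-trivial has a Kulikov model over an unramified extension. Potential semistable reduction is not assumed, and there is no condition on $p$, on the degree, or on the residue field. This extends the N\'eron--Ogg--Shafarevich criterion of \cite{LM18,CLL19b} from trivial to unipotent monodromy.
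\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Throughout, $K$ is the fraction field of an excellent Henselian DVR $\cO_K$ whose residue field $k$ has characteristic $p>0$. The characteristic of $K$ may be $0$ or $p$. We write $K^{\rm s}$ for a separable closure, $I_K$ for the inertia group, and $\ell$ for a prime different from $p$. We fix a K3 surface $X/K$.

\begin{definitionu}
By a \emph{model} of $X$ we mean an algebraic space $\cX$, proper and flat over $\cO_K$, with generic fibre $X$. It is \emph{strictly semistable} if it is \'etale locally smooth over $\cO_K[x_1,\dots,x_r]/(x_1\cdots x_r-\varpi)$, for a uniformiser $\varpi$, and the components of $\cX_k$ are smooth. It is a \emph{Kulikov model} if in addition $\omega_{\cX/\cO_K}$ is trivial.
\end{definitionu}

Complex degenerations acquire such models after a base change \cite{Kul77,PP81}. In residue characteristic $p$ this has usually been imposed as a hypothesis.

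\begin{AssumptionStar}
For some finite extension $L/K$, the surface $X_L$ has a Kulikov model.
\end{AssumptionStar}

The standard way to verify $(\star)$ is to find a semistable model over a large extension and then to run the minimal model program \cite{Mau14,Mat15,TY23}. For perfect $k$ this works, for instance, if $X$ has a polarisation of degree less than $p-4$.

\subsection*{Trivial monodromy}
The extension in $(\star)$ may be wildly ramified or inseparable. The content of the following theorem is that it can be replaced by an unramified one when the monodromy is trivial. It is \cite[Theorem 1.3]{LM18} in characteristic $0$ and \cite[Theorem 3]{CLL19b} in characteristic $p$.

\begin{theoremn}[Liedtke--Matsumoto, Chiarellotto--Lazda--Liedtke]\label{thm:old}
Suppose that $k$ is perfect and that $X$ satisfies $(\star)$. Then $I_K$ acts trivially on $H^2_\et(X_{K^{\rm s}},\Q_\ell)$ if and only if $X$ has a smooth model over a finite unramified extension of $K$.
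\end{theoremn}

The obstruction to a smooth model over $K$ itself is determined in \cite{CLL19a,CLL19b}. Bragg and Yang \cite{BY23} obtain potential good reduction without $(\star)$ in a number of cases, using Hecke orbits.

\subsection*{Unipotent monodromy}
For abelian varieties, the N\'eron--Ogg--Shafarevich criterion is complemented by Grothendieck's theorem that semistable reduction is equivalent to unipotent monodromy \cite[Exp.~IX]{SGA7}. Our main result is the corresponding statement for degenerating K3 surfaces. It does not require $(\star)$, and $k$ need not be perfect.

\begin{theoremn}\label{thm:main}
Suppose that $I_K$ has infinite image in $\mathrm{GL}(H^2_\et(X_{K^{\rm s}},\Q_\ell))$. Then the following are equivalent:
\begin{enumerate}
\item $I_K$ acts unipotently on $H^2_\et(X_{K^{\rm s}},\Q_\ell)$;
\item $X$ has a strictly semistable model over a finite unramified extension of $K$;
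\item $X$ has a Kulikov model over a finite unramified extension of $K$.
\end{enumerate}
In particular, every such $X$ satisfies $(\star)$, with $L/K$ separable.
\end{theoremn}

So, under the hypotheses of Theorem \ref{thm:old}, the criterion holds for all three types of reduction.

\begin{theoremn}\label{thm:all}
Suppose that $k$ is perfect and that $X$ satisfies $(\star)$, which is automatic if the monodromy is infinite. Then $X$ has a Kulikov model over a finite unramified extension of $K$ if and only if $I_K$ acts unipotently on $H^2_\et(X_{K^{\rm s}},\Q_\ell)$ for one, equivalently every, $\ell\ne p$.

If $K$ is complete and $k$ is finite, this is also equivalent to $H^2_\et(X_{K^{\rm s}},\Q_p)$ being semistable when $\mathrm{char}(K)=0$, and to the $(\varphi,\nabla)$-module $H^2_{\rm rig}(X/\mathcal R)$ over the Robba ring being unipotent when $\mathrm{char}(K)=p$.
\end{theoremn}

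The first of the following consequences is a semistable counterpart of the inseparable descent theorem of \cite{CLL19b}.

\begin{corollaryu}
Under the hypotheses of Theorem \ref{thm:all}, the surface $X$ has a Kulikov model
\begin{enumerate}
\item over an unramified extension, if it has one over a finite purely inseparable extension;
\item over an unramified extension, if $I_K$ acts trivially on $H^2_\et(X_{K^{\rm s}},\Z/r)$ for some $r\geq3$ prime to $p$;
\item over a tamely ramified extension, if $p\geq 23$.
\end{enumerate}
\end{corollaryu}

\begin{remarku}
We do not remove $(\star)$ for surfaces with finite monodromy, for which we rely on Theorem \ref{thm:old}. The unramified extension cannot be omitted from Theorem \ref{thm:all}: a Kulikov model with trivial monodromy is smooth \cite[Theorem 6.4]{CL16}, so the examples of \cite[\S7]{LM18} and \cite[\S5]{CLL19b} apply.
\end{remarku}

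We do not obtain the Kulikov model by improving a given model of $X$. Instead we write down a formal family of Kulikov models over a regular local ring $A$, and we prove that the period map identifies $A$ with a complete local ring at the boundary of an integral Shimura variety. The $K$-point defined by $X$ then pulls the family back to $\cO_K$, with no extension of $K$.

This follows the pattern of the Tate curve and of \cite{FC90}. Over $\CC$, families of Kulikov models and their period maps at the boundary are due to Friedman and Scattone \cite{Fri83b,Fri84,FS86}, and were developed further by Alexeev and Engel \cite{AE23}. The deformation theory of log K3 surfaces in characteristic $p$ goes back to Nakkajima \cite{Nak00}. The integral boundary charts are those of Madapusi Pera \cite{MP19}.

\subsection*{Organisation}
The complex theory is recalled in \S\ref{sec:complex}. In \S\ref{sec:families} we construct the formal families, and in \S\ref{sec:alg} we algebraise their fibres. In \S\ref{sec:boundary} we attach to $X$ a boundary divisor of a Shimura variety, and in \S\ref{sec:period} we show that the period map is an isomorphism there. The results above are deduced in \S\ref{sec:main}.

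\section{Review of degenerations over \texorpdfstring{$\CC$}{C}}\label{sec:complex}

Let $\LL$ be the K3 lattice. Second cohomology is always twisted so as to have weight $0$. A \emph{nilpotent orbit} will mean a lattice isometric to $\LL$, a nilpotent operator $N\neq0$ such that $\exp(N)$ is an integral isometry, and the $\exp(\CC N)$-orbit of a limit Hodge filtration of K3 type for $N$. One can write
\[ Nx=(x\cdot\lambda)\delta-(x\cdot\delta)\lambda,\qquad \lambda\in M:=\delta^\perp/\delta,\qquad \lambda^2=2n\ge0, \]
with $\delta$ primitive and isotropic. We call the orbit \emph{primitive} if $\lambda$ is primitive, or equivalently if $\exp(N/r)$ is not integral for any integer $r>1$.

If $n>0$, put $J=\Z\delta$ and $G=J\otimes\Gm=\Gm$. If $n=0$, let $J$ be the saturation of $\Z\delta+\Z\lambda$ and let $G$ be the elliptic curve with $H_1(G,\Z)=J$ as Hodge structures. The lattice $\Lambda=\ker N/J$ has signature $(1,18)$ in the first case, and is even unimodular of signature $(1,17)$ in the second. The mixed Hodge structure on $\ker N$ is an extension of $\Lambda$ by $J$. Its class is a homomorphism $\psi:\Lambda\to G(\CC)$.

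\begin{lemma}\label{lem:orbits}
Consider two primitive nilpotent orbits with the same $n$. Suppose that we are given an isometry $\Lambda\cong\Lambda'$ and an isomorphism $G\cong G'$ which match $\psi$ with $\psi'$. If $n>0$, suppose that the latter is the identity of $\Gm$ and that the former extends to an isometry $(M,\lambda)\cong(M',\lambda')$. Then they are induced by an isomorphism of nilpotent orbits.
\end{lemma}

\begin{proof}
Write $F^1=\CC\omega$. If $n>0$, lift the isometry of $M$ so as to identify the two lattices, with their vectors $\delta$ and operators $N$, and normalise $\omega\cdot\delta=1$. As $\omega^2=0$, the vector $\omega$ is determined by the linear form it defines on $\delta^\perp$. The integral isometries which are trivial on $\delta$ and $M$ translate this form by $\Hom(M,\Z)$, and $\exp(\CC N)$ translates it by $\CC\lambda$. The quotient by these translations is $\Hom(\lambda^\perp,\CC^\times)$, and the class of $\omega$ in it is $\psi$.

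If $n=0$, the data give an isometry $J^\perp\cong J'^\perp$ of mixed Hodge structures. It extends to the whole lattice, which has the form $(J\oplus J^\vee)\oplus\Lambda$. The extension takes $N$ to $\pm N'$, and the sign is $+$ because both operators polarise. Now $F^0\cap J^\perp_\CC$ determines $\omega$ up to a scalar and up to adding some $j\in J_\CC$. If $\omega+j$ is isotropic, then $\omega\cdot j=0$, so that $j\in\CC\, N\omega$.
\end{proof}

Let $Y=\bigcup Y_i$ be the singular special fibre of a Kulikov model over a disc, and let $D_{ij}\subset Y_i$ be the curve $Y_i\cap Y_j$. Set
\[ \widetilde\Lambda(Y)=\Big\{(c_i)\in\bigoplus H^2(Y_i,\Z): c_i\cdot D_{ij}=c_j\cdot D_{ji}\Big\},\qquad \xi_i=\sum_j(D_{ji}-D_{ij}), \]
and $\Lambda(Y)=\widetilde\Lambda(Y)/\langle\xi_i\rangle$. The obstruction to representing a class by a line bundle is a homomorphism $\psi_Y$ from $\widetilde\Lambda(Y)$ to $\Gm$ if there are triple points, and to the Jacobian of a double curve otherwise. It is called the \emph{period} of $Y$, and it kills the $\xi_i$. The following is proved in \cite{Fri84,FS86}; see also \cite[\S3.3 and \S4]{AE23}.

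\begin{theorem}[Friedman--Scattone]\label{thm:FS}
The number of triple points of $Y$ is $\lambda^2$. If there are none, the divisibility of $\lambda$ is the number of double curves. The specialisation map $H^2(Y,\Z)\to\ker N$ is surjective. It identifies $J$ with $H^2$ of the dual complex, respectively with $H^1$ of a double curve, and it identifies $(\Lambda,\psi)$ with $(\Lambda(Y),\psi_Y)$.
\end{theorem}

The nilpotent orbit depends only on $Y$ with its log structure, and its lattice and monodromy vary in a local system in families of such log surfaces. By Artin approximation, all of this applies equally to Kulikov models over $\CC[[t]]$.

\section{Families of Kulikov surfaces in mixed characteristic}\label{sec:families}

Let $W\subset\CC$ be a strict Henselisation of $\Z_{(p)}$, and fix a power $\ell^a\geq3$. For $n>0$, let $G=\Gm$ over $B=\Spec W$. For $n=0$, let $G$ be the universal elliptic curve over the modular curve $B/W$ of full level $\ell^a$.

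\begin{proposition}\label{prop:surfaces}
For each $n\geq0$ there are a lattice $\Lambda_n$ and a proper flat family $Y$ of strict normal crossing surfaces with $2n$ triple points over $\cH:=\Hom(\Lambda_n,G)$, with $\Lambda(Y)=\Lambda_n$ and with the tautological period. For every local scheme $T$ over $\cH$:
\begin{enumerate}
\item $\Pic(Y_T)$ is the kernel of $\psi_Y:\widetilde\Lambda(Y)\to G(T)$;
\item $Y_T$ has a log structure of semistable type, which is log smooth over $(T,1\mapsto0)$;
\item the fibres satisfy $\omega_Y\cong\cO_Y$, $H^1(Y,\cO_Y)=0$ and $H^2(Y,\mathcal T_Y^{\log})=0$.
\end{enumerate}
Moreover, the nilpotent orbits of the complex fibres are primitive.
\end{proposition}

The surfaces used for $n>0$ are in the classical minus-one form. For related computations over $\CC$, see \cite{FS86}, \cite{Laz08} and \cite[\S7]{AE23}. The point here is that no prime has to be inverted.

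\begin{proof}
\emph{The surfaces for $n>0$.} For $n\ge2$, let $\Delta$ be the boundary of the chain of tetrahedra $[i,i+1,i+2,i+3]$, $1\le i\le n-1$. For $n=1$, let $\Delta$ consist of two triangles glued along their boundaries. Then $\Delta$ is a sphere with $2n$ triangles, its valencies are at most $6$, and it has two adjacent vertices of valency less than $6$.

To a vertex $i$ of valency $r$ we attach a rational surface $Y_i$ with an anticanonical cycle of $r$ curves of square $-1$. We obtain it from a toric surface by blowing up smooth points of the boundary, as follows.
\begin{itemize}
\item For $r=6$, take the toric del Pezzo surface of degree $6$, and no points.
\item For $r=5$, take that of degree $7$, and one point on each boundary curve of square $0$.
\item For $r=4$, take $\PP^1\times\PP^1$, and one point on each side.
\item For $r=3$, take $\PP^2$, and two points on each side.
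\item For $r=2$, take $\PP^2$ with $2$, $3$ and $3$ points on its sides, and then contract the first side.
\end{itemize}
Coincident points are blown up successively on the strict transform of the boundary. We glue the $Y_i$ along their boundary curves according to $\Delta$.

For $r\le5$, the boundary curves are linearly independent in $\Pic(Y_i)$ modulo every prime. Indeed, their Gram matrix is unimodular for $r=5$, and for $r\le4$ exceptional classes provide a dual basis. For $r=6$, a relation between them modulo a prime is given by a linear function on the fan. It is therefore trivial as soon as two adjacent coefficients vanish.

\emph{The lattice.} For a $1$-cochain $c$ on $\Delta$, put $\gamma(c)=\sum_{i,j}c_{ij}D_{ij}$, an element of the unimodular lattice $\Pi=\bigoplus\Pic(Y_i)$. Suppose that $\gamma(c)$ vanishes modulo some prime. Call a vertex \emph{null} if $c$ vanishes modulo that prime on all edges through it. By the previous paragraph, vertices of valency less than $6$ are null, and if two vertices of a triangle are null then so is the third. So all vertices are null. Hence $\gamma$ is injective and its image $Q$ is primitive.

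We have $\widetilde\Lambda(Y)=Q^\perp$, and expanding the square gives
\[ \gamma(c)^2=-\sum_{\text{triangles }ijk}(c_{ij}+c_{jk}+c_{ki})^2 .\]
So the radical of $Q$ is the image of the coboundaries, which is $\langle\xi_i\rangle$, and $Q/\langle\xi_i\rangle$ is the negative definite root lattice $A_{2n-1}$. Its orthogonal complement in the unimodular lattice $\langle\xi_i\rangle^\perp/\langle\xi_i\rangle$ is $\Lambda_n:=\Lambda(Y)$. Thus $\Lambda_n$ has discriminant $\pm2n$. Since $\Pic(Y_i)$ has rank $10-r$, Euler's formula shows that $\Lambda_n$ has rank $19$.

\emph{The periods.} Our surfaces form a family over a split torus over $W$. It has a coordinate $z_E$ for the position of each blown-up point, with exceptional class $E$, and a coordinate $w_D$ for the gluing of each double curve $D$. The Mayer--Vietoris resolution of $\cO_Y^\times$ defines $\psi_Y$, with values in $H^2(\Delta,\Gm)=\Gm$. It also proves (1), because $H^1(\Delta,\Gm)=0$.

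Moving a point by $z$ changes the restriction of a class $c$ to the boundary cycle by $z^{\pm c\cdot E}\in\Pic^0=\Gm$. Changing a gluing has the analogous effect. Hence $\psi_Y(c)$ is a unit of $W$ times $\prod z_E^{\pm c\cdot E}\prod w_D^{\pm c\cdot D}$. The exceptional classes and boundary curves generate $\Pi$, so the map $c\mapsto(c\cdot E,c\cdot D)$ is a split injection on $\widetilde\Lambda(Y)$. Therefore the period map from our torus to $\Hom(\widetilde\Lambda(Y),\Gm)$ has a section. We pull the family back along this section and restrict it to $\cH$.

\emph{The case $n=0$.} For $i=0,1$, embed $G$ in a plane by a line bundle of degree $3$, and blow up nine points of $G$ to obtain $Y_i$. Glue $Y_0$ to $Y_1$ along $G$. The parameters form $\Hom(\Pi,G)\cong G^{20}$. Up to signs, the period map is restriction to the primitive sublattice $\widetilde\Lambda(Y)=\xi_0^\perp$. So it again has a section, and (1) holds as before. The lattice $\Lambda_0=\xi_0^\perp/\xi_0$ is even unimodular of signature $(1,17)$.

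\emph{The log structure.} By (1) there are line bundles $\cL_i$ of class $\xi_i$ on $Y_T$, and their product is trivial. The dual complex of $Y_i'=\bigcup_{j\ne i}Y_j$ is contractible, so $\cL_i|_{Y_i'}\cong\cO(Y_i\cap Y_i')$. Extend the canonical section by zero over $Y_i$ to obtain a section $s_i$ of $\cL_i$, which is locally an equation of $Y_i$. The pairs $(\cL_i,s_i)$ and a trivialisation of $\bigotimes\cL_i$ define the log structure in (2).

The first two assertions of (3) follow from (1) and from the Mayer--Vietoris resolution of $\cO_Y$. By duality, the third amounts to $H^0(Y,\Omega_Y^{1,\log})=0$. This vector bundle restricts to $\Omega^1_{Y_i}(\log\sum_jD_{ij})$ on $Y_i$. If $Y_i$ is not toric, its boundary curves are independent in $H^1(Y_i,\Omega^1)$, so the residue sequence shows that the restriction has no non-zero sections. If $Y_i$ is toric, the restriction is a trivial bundle, so a section which vanishes on a neighbouring component vanishes on $Y_i$. This proves (3).

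Finally, the complex fibres are smoothable by \cite{Fri83a}, so Theorem \ref{thm:FS} applies to them. If $n=0$, there is one double curve, so $\lambda$ is primitive. If $n>0$ and $\lambda$ has divisibility $r$, then $\lambda^\perp=\Lambda_n$ has discriminant $\pm2n/r^2$, so $r=1$.
\end{proof}

For $n>0$, the lattices $M$ of the complex fibres form a local system of overlattices of the constant lattice $\Lambda_n\oplus\Z\lambda$. As $\cH(\CC)$ is connected, they define a single overlattice $M_n$.

Now let $\bar h\in\Lambda_n$ have square $2d>0$, and write $\bar h=mh_0$ with $h_0$ primitive. Let $\cH_h\subset\cH$ be the closure of the locus in $\cH[1/p]$ where $\psi(h_0)$ has exact order $m$. It is a power of $G$ over $\Spec W[z]/\Phi_m(z)$ if $n>0$, and over the modular curve of Drinfeld $\Gamma_1(m)$-structures on $G$ if $n=0$. So it is regular \cite[Theorem 5.1.1]{KM85}, and its generic fibre has dimension $18$. It need not be smooth over $W$ if $p\mid m$.

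\begin{proposition}\label{prop:smoothing}
Let $A_0$ be the completed strict local ring of $\cH_h$ at a point $y$ of characteristic $p$. Then there exist:
\begin{enumerate}
\item a complete regular local $W$-algebra $A$, and $0\ne t\in A$ with $A/t=A_0$;
\item a proper $t$-adic formal scheme $\fY$, log smooth over $(A,1\mapsto t)$, which lifts $Y_{A_0}$;
\item a line bundle $\cL$ on $\fY$ whose class in $\Lambda_n$ is $\bar h$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $A_0^+$ be the completed strict local ring of $\cH$ at $y$, and put $A^+=A_0^+[[t]]$. By Proposition \ref{prop:surfaces} and \cite[Proposition 3.14]{Kat89}, the family $Y_{A_0^+}$ has a log smooth $t$-adic lift to $A^+$.

Let $c\in\widetilde\Lambda(Y)$ be the class of a line bundle on the closed fibre. Since $h^1(\cO)=0$ and $h^2(\cO)=1$, the locus over which this bundle extends is defined by one equation $f_c\in A^+$, by the argument of \cite[Proposition 1.5]{Del81}. Grothendieck's existence theorem, applied modulo each power of $t$, shows that the extension is a $t$-adic line bundle. If $\psi_y(c)\ne0$, we put $f_c=1$. By Proposition \ref{prop:surfaces}(1), the reduction of $f_c$ modulo $t$ defines the subscheme $\{\psi(c)=0\}$.

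Take $c$ to be $m$ times a lift of $h_0$. If $p\nmid m$, put $f=f_c$. If $p\mid m$, then taking $p$-th powers of line bundles shows that $f_{c/p}$ divides $f_c$, and we put $f=f_c/f_{c/p}$. In either case, $f$ modulo $t$ defines a $W$-flat divisor with the same generic fibre as $\cH_h$, because the prime-to-$p$ part of the order of $\psi(h_0)$ is locally constant. So $A=A^+/f$ satisfies $A/t=A_0$, and $t$ is not a zero divisor in $A$. As $A_0$ is regular, so is $A$.
\end{proof}

\section{Algebraising the fibres}\label{sec:alg}

The bundle $\cL$ need not be nef on the closed fibre, and we do not algebraise $\fY$ over $A$. It is enough to do so over DVRs.

\begin{lemma}\label{lem:alg}
Let $V$ be an excellent DVR with fraction field $F$.
\begin{enumerate}
\item A smooth, proper, connected rigid surface over $\widehat F$ with a big line bundle is projective.
\item If $Z/F$ is projective, then every proper flat formal model of $Z_{\widehat F}^{\rm an}$ is the completion of a model of $Z$ over $V$.
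\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the rigid Chow--Kodaira theorem; see \cite[\S5]{Uen87} and \cite[\S4.1]{Mit09}. We recall the argument. After blowing up points, a power of the bundle defines a generically finite morphism to a projective space. The contracted curves have negative definite intersection matrix, so some combination of them is relatively ample. Thus the blow-up is projective by \cite{Con06}, and Castelnuovo's criterion finishes the proof.

For (2), start from any projective model of $Z$. By Raynaud's theorem, after a blow-up centred in its special fibre, its completion maps to the given formal model. This map is a formal modification, so Artin's contraction theorem \cite[Theorem 3.1]{Art70} applies.
\end{proof}

Let $(A,t,\fY,\cL)$ be as in Proposition \ref{prop:smoothing}. The complexes $R\Gamma(\fY,\cL^j)$ are perfect and commute with $t$-adic base change, and their Euler characteristic is $dj^2+2$. The log canonical bundle of $\fY$ is trivial, since it is so on $Y$ and $H^1(Y,\cO_Y)=0$.

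Suppose that $A$ maps to a complete DVR in which $t$ is a non-zero non-unit. By duality, $\cL$ or $\cL^{-1}$ is big on the rigid generic fibre of the pullback of $\fY$. By Lemma \ref{lem:alg}, this fibre is a projective K3 surface, and the pullback of $\fY$ is the completion of a model of it.

In particular, put $\kappa=\Frac A_0$ and fix a $W$-linear isomorphism $\widehat{A_{(t)}}\cong\kappa[[t]]$. We obtain a Kulikov model over $\kappa[[t]]$. Line bundles on its generic fibre extend to the model, and their intersection numbers can be computed in the kernel of $\psi:\Lambda_n\to G(\kappa)$. This kernel has rank one. So after possibly inverting $\cL$, which changes its class to $-\bar h$, we may assume that $\cL$ is ample on that generic fibre.

By descent along $\Frac A\subset\kappa(\!(t)\!)$, the ring $\bigoplus_jH^0(\fY,\cL^j)\otimes\Frac A$ is the section ring of a polarised K3 surface $X_\eta$ over $\Frac A$. Spreading out one degree at a time, we find a countable multiplicative set $S\subset A\setminus\{0\}$ with the following two properties:
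\begin{itemize}
\item $S^{-1}H^i(\fY,\cL^j)=0$ for all $i,j>0$;
\item $\bigoplus_jS^{-1}H^0(\fY,\cL^j)$ is the section ring of a family $X_S$ of polarised K3 surfaces over $S^{-1}A$.
\end{itemize}
The next lemma compares $X_S$ with all the other fibres of $\fY$ away from $t=0$.

\begin{lemma}\label{lem:spec}
Let $A'$ be a complete Noetherian local ring and an $A$-algebra, with $t$ in its maximal ideal. Let $\fq$ be a maximal ideal of $A'[1/t]$, and let $X_\fq$ be the K3 surface defined by $\fY$ over the complete discretely valued field $\kappa(\fq)$. Let $A'_\fq\to V$ be a local homomorphism to a complete DVR which kills no element of $S$. Then $X_S\otimes\Frac V$ has a smooth model over $V$ whose special fibre is the base change of $X_\fq$.
\end{lemma}

\begin{proof}
Over the Artinian Tate ring $A'_r=A'[1/t]/\fq^r$, the formal scheme $\fY$ defines a smooth proper adic space $Z_r$, and $Z_1=X_\fq^{\rm an}$. We claim that the $Z_r$ are the analytifications of a compatible system of smooth proper schemes.

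Suppose that $Z_r$ has been algebraised. Algebraic lifts to $A'_{r+1}$ exist because $H^2(X_\fq,\mathcal T)=0$ \cite{RS76}. They form a torsor under $H^1(X_\fq,\mathcal T)\otimes\fq^r/\fq^{r+1}$. The analytic lifts form a torsor under the corresponding analytic group, which is the same by GAGA. This proves the claim.

In the same way, GAGA for $H^i(X_\fq,\cO)$ algebraises $\cL$. By d\'evissage, the algebraic cohomology of $\cL^j$ over $A'_r$ agrees with the analytic cohomology, which is $R\Gamma(\fY,\cL^j)\otimes^{\mathbf L}_AA_r'$.

Pulling the system back to $V$, we get a smooth proper formal scheme over $V$ with the required special fibre. On its rigid generic fibre, the section ring of $\cL$ is that of $X_S\otimes\Frac V$, by the choice of $S$. By Lemma \ref{lem:alg}, the formal scheme comes from a smooth model of a K3 surface. That surface is birational, and hence isomorphic, to $X_S\otimes\Frac V$.
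\end{proof}

\begin{corollary}\label{cor:kummer}
The Galois action on $H^2_\et(X_{\bar\eta},\Z_\ell(1))$ factors through the extension of $\Frac A$ generated by the prime-to-$p$ roots of $t$.
\end{corollary}

\begin{proof}
Let $\fq_0\ne(t)$ be a prime of $A$ of height one. Choose a prime $\mathfrak p\supset(\fq_0,t)$ of height two, put $A'=\widehat{A_{\mathfrak p}}$, and let $\fq$ be a minimal prime over $\fq_0A'$. Lemma \ref{lem:spec} shows that $X_\eta$ has good reduction over $V=\widehat{A'_\fq}$. By excellence, $A_{\fq_0}\to V$ has ramification index one and separable residue extension. So the representation is unramified at $\fq_0$.

By purity it is unramified on $\Spec A[1/t]$. It is tame along $t=0$, because $\kappa$ has characteristic $0$. Since $A$ is regular and strictly Henselian, Abhyankar's lemma gives the result.
\end{proof}

\section{The boundary of the Shimura variety}\label{sec:boundary}

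In this section and the next, $\cO_K$ is complete with separably closed residue field, and so is a $W$-algebra. We assume that $I_K$ acts unipotently and non-trivially on $H^2_\et(X_{K^{\rm s}},\Q_\ell)$.

\subsection*{The level}
Choose a primitive polarisation of $X$, of degree $2d$. Choose a primitive vector $h\in\LL$ of square $2d$, and an isometry $\LL\otimes\Z_\ell\cong H^2_\et(X_{K^{\rm s}},\Z_\ell(1))$ which takes $h$ to the polarisation. The image of $I_K$ is pro-$\ell$, so it is topologically generated by one element $\exp(N_X)$. Put
\[ U=\exp(\Q_\ell N_X)\cap\mathrm{SO}(\LL\otimes\Z_\ell). \]
Let $\sK\subset\mathrm{SO}(\LL\otimes\widehat\Z)$ be the group of elements which fix $h$ and are congruent modulo $\ell^a$ to an element of $U$. We take $a$ to be large. Then all eigenvalues of elements of $\sK_\ell$ are close to $1$, so $\sK$ is neat.

A \emph{level structure} is a $\sK_\ell$-orbit of isometries as above. Let $\cM$ be the smooth locus over $W$ of the moduli space of primitively polarised K3 surfaces of degree $2d$ with a level structure. The non-smooth points of the moduli space are supersingular \cite[\S2]{Ogu79}. Such surfaces have Picard number $22$ \cite{MP15,KMP16,IIK21}, and so have finite monodromy. Hence $X$ defines a point of $\cM(K)$.

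Put $P=h^\perp$, and let $\mathrm{Sh}$ be the Shimura variety of $\mathrm{SO}(P)$ of level $\sK$ over $W[1/p]$. The period map $\cM[1/p]\to\mathrm{Sh}$ is an open immersion, and is compatible with the $\ell$-adic local systems \cite[\S5]{MP15}.

To compactify, we pass to $\mathrm{GSpin}(P)$. As in \cite[\S2]{IIK21}, embed $P$ primitively in a lattice of signature $(2,20)$ which is self-dual at $p$, and let $C$ be the Clifford algebra of that lattice. At primes $v\ne\ell$, take as level the stabiliser of $C\otimes\Z_v$. It is an extension of $\sK_v$ by $\Z_v^\times$. At $\ell$, take the product of $1+\ell^a\Z_\ell$ with the lift of $\sK_\ell$ to the spin group given by the exponential.

The resulting Shimura variety is a Galois cover of $\mathrm{Sh}$ with group $(\Z/\ell^a)^\times/\{\pm1\}$. Its geometric components are defined over $W[1/p]$ and are indexed by $\Z_\ell^\times/(1+\ell^a\Z_\ell)^2$. The covering group acts on this set through $z\mapsto z^2$, hence freely. So we may identify $\mathrm{Sh}$ with a union of components of this Shimura variety, which is of Hodge type.

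Let $\cS/W$ be the normalisation in $\mathrm{Sh}$ of the Siegel moduli space attached to $C$. If necessary we use Zarhin's trick, which replaces $C$ by copies of $C$ and its dual and affects nothing below. The period map extends to an \emph{\'etale} morphism
\[ \cM\longrightarrow\cS . \]
This is \cite[\S5]{MP15} for odd $p$, and \cite[Appendix A]{KMP16} together with \cite[\S\S5--6]{IIK21} in general. Those references use a model which need not be normal. The image of $\cM$ lies in its smooth locus, where normalisation changes nothing. Let $x\in\cS(K)$ be the image of $X$.

\subsection*{The charts}
We use the toroidal compactifications $\cS^\Sigma$ of \cite[Theorem 1 and \S4.1]{MP19}, which exist for every $p$ and every level at $p$. They are normal and proper over $W$, and have the following properties.
\begin{enumerate}
\item[(B1)] To each boundary stratum belong a normal $W$-flat scheme $\Xi$, which is a torsor under a split torus $T$ over some base, and a cone $\sigma\subset X_*(T)_{\mathbb R}$. The completion of $\cS^\Sigma$ along the stratum is that of the torus embedding $\Xi(\sigma)$ along its closed stratum. So on a completed strict local ring at the boundary, each character $\mu$ of $T$ gives a meromorphic function $q^\mu$. It is defined up to units, and is invertible over $\cS$.
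\item[(B2)] The scheme $\Xi$ is finite over the corresponding Siegel chart, which is a moduli space of polarised $1$-motives. At a complex point, the realisation of the $1$-motive is $C$ with its limit mixed Hodge structure.
\item[(B3)] The lattice $X_*(T)$ consists of the operators $N$ in the centre of the nilpotent radical at the cusp for which $\exp(N)$ preserves the lattice and the level structure. Let $(N_i)$ and $(\mu_i)$ be dual bases of $X_*(T)$ and $X^*(T)$. On a local ring as in (B1), the $\ell$-adic monodromy is $\exp(\sum\chi_iN_i)$, where $\chi_i$ is the $\ell$-adic Kummer character of $q^{\mu_i}$.
\item[(B4)] If $\sigma$ is a ray with primitive generator $N$, the complex points of the stratum classify nilpotent orbits with operator $N$, with a Hodge class $h$ and a level structure. A $\CC(\!(t)\!)$-point with such a nilpotent orbit extends to an arc which meets the stratum transversally at the corresponding point.
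\end{enumerate}
The formula in (B3) holds because the Tate module of the degenerating abelian scheme is that of its $1$-motive.

By properness, $x$ extends to an $\cO_K$-point of $\cS^\Sigma$. Its closed point $\bar x$ lies in the boundary, since the monodromy is non-trivial. The valuations of the $q^\mu(x)$ define a non-zero element of $X_*(T)$, and we refine $\Sigma$ so that it contains the ray through this element. Then $\bar x$ lies on an irreducible component $\cD$ of the stratum of that ray.

The scheme $\cD$ is normal and flat over $W$, and it is a Cartier divisor in $\cS\cup\cD$. The part $\Xi_\cD$ of the chart over $\cD$ is the $\Gm$-torsor of its normal bundle. Let $R$ and $R_0$ be the completed strict local rings of $\cS^\Sigma$ and of $\cD$ at $\bar x$, so that $R\cong R_0[[q]]$.

Fix a complex point $b$ of $\cD$ over $W$ which lies over the generic point. We mark the data of its nilpotent orbit with a subscript $b$.

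\begin{lemma}\label{lem:prim}
Some isometry in the level structure of $b$ takes $\Q_\ell N_X$ to $\Q_\ell N_b$. The nilpotent orbit of $b$ is primitive.
\end{lemma}

\begin{proof}
By (B3), the monodromy on $\Spec R[1/q]$ is generated by $\exp(N_b)$. Pulling back along $x$ gives the first assertion. If $\exp(N_b/r)$ is integral, it therefore corresponds to an element of $U$, and so preserves the level structure. Then $N_b/r\in X_*(T)$, which forces $r=1$.
\end{proof}

Write $\lambda_b^2=2n$. If $n=0$, choose any isometry $\Lambda_b\cong\Lambda_0$. If $n>0$, choose one which comes from an isometry $(M_b,\lambda_b)\cong(M_n,\lambda)$. This is possible because primitive vectors of equal square in the even unimodular lattice of signature $(2,18)$ are conjugate.

Let $\bar h=mh_0\in\Lambda_n$ be the image of $h$, with $h_0$ primitive. For a lift $\tilde h_0\in\ker N_b$ of $h_0$, we have $h=m\tilde h_0+j$ with $j\in J_b$. Since $h$ is primitive, $j$ has order $m$ in $J_b/m$. Since $h$ is a Hodge class, $\psi_b(h_0)$ is the torsion point $\pm j/m$. So $\psi_b(h_0)$ has exact order $m$.

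\begin{proposition}\label{prop:integral}
\leavevmode
\begin{enumerate}
\item There are a finite cover $\cD'\to\cD$ with $\cD'$ normal and integral, a lift of $b$ to $\cD'$, and a generically finite $W$-morphism $\pi:\cD'\to\cH_h$ such that $\pi(b)$ is $(G_b,\psi_b)$.
\item No geometric fibre of $\Xi_\cD\to\Spec W$ contains a complete curve.
\end{enumerate}
\end{proposition}

\begin{proof}
Clifford multiplication embeds $P_b\otimes\Q$ in $\End(C_b)\otimes\Q$ as a mixed Hodge structure. A class $\mu\in\Lambda_b$ orthogonal to $\bar h$ thus gives a Hodge class in $\gr_0\End(C_b)$. By functoriality, $\psi_b(\mu)$ maps to the extension class of $\mu$ in $\End(C_b)$, which is the commutator of $\mu$ with the extension classes of $C_b$. Moreover $J_b\otimes\Q$ is a direct summand of the corresponding graded piece of $\End(C_b)\otimes\Q$. This expresses a non-zero multiple of $\psi_b(\mu)$ in terms of the $1$-motive of (B2). As $\psi_b(\bar h)=0$, the same follows for every $\mu\in\Lambda_b$.

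Suppose that $n>0$. The $1$-motive then has no abelian part, so $\Xi$ is a torus torsor over a finite $W$-scheme. In particular it is affine, which gives (2), and $\Xi_\cD\to\cD$ has a section. Along this section, the $1$-motive is given by finitely many units on $\cD$. By the first paragraph, a power of each $\psi_b(\mu)$ is a monomial in these units. So the $\psi_b(\mu)$ are units on a finite normal cover $\cD'$, and they define $\pi:\cD'\to\cH$.

Suppose that $n=0$. Then $T=\Gm$, and $\cD$ is a component of the base of the torsor. The abelian part $\mathcal B$ of the $1$-motive is therefore defined over $\cD$, as are the sections of $\mathcal B$ and $\mathcal B^\vee$ which belong to the $1$-motive. Since $J_b$ is primitive and isotropic, $C_b$ is a free module over the exterior algebra of $J_b$. The operator $N_b$ acts through $\bigwedge^2J_b$. So multiplication gives an isomorphism of integral Hodge structures
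\[ J_b\otimes\gr_0C_b\cong\gr_{-1}C_b , \]
which says that $\mathcal B_b$ is isomorphic to a power of $G_b$. By the first paragraph, a multiple of each $\psi_b(\mu)$ is a sum of images of the given sections under homomorphisms to $G_b$.

It follows that $G_b$, its $\ell^a$-torsion, these homomorphisms and the points $\psi_b(\mu)$ are defined over a finite extension of the function field of $\cD$. Let $\cD'$ be the normalisation of $\cD$ in that extension. Since $\mathcal B$ is an abelian scheme, the $j$-invariant of $G_b$ is regular on $\cD'$, and we get a morphism $\cD'\to B$. Homomorphisms of abelian schemes extend over a normal base \cite[I.2.7]{FC90}, and so do division points of sections. This gives $\pi:\cD'\to\cH$.

The same argument shows that $\mathcal B$ is a power of $G$ over all of $\cD'$. On a complete curve the $j$-invariant is constant, and hence so is the moduli point of the polarised abelian variety $\mathcal B$. The fibres of the Siegel chart over such a point are quasi-affine: they are torus torsors over abelian varieties, and one of the associated line bundles is ample. Now (2) follows from the finiteness in (B2).

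In both cases $\pi$ factors through $\cH_h$, since it does so at the generic point. The relations used above come from linear algebra in the local system, so they also hold at all complex points near $b$. Hence $\pi$ computes $(G,\psi)$ near $b$, and its fibres there are countable by Lemma \ref{lem:orbits}. So $\pi$ is generically finite.
\end{proof}

\section{The period map at the boundary}\label{sec:period}

Choose a point $x'\in\cD'$ over $\bar x$, and put $y=\pi(x')$. Let $R_0'$ and $A_0$ be the completed strict local rings of $\cD'$ at $x'$ and of $\cH_h$ at $y$. Then $R_0\subset R_0'$ is a finite extension of normal domains. The generic fibres of $\cD'$ and $\cH_h$ both have dimension $18$, so $\pi$ dominates a component of $\cH_h$. By Zariski's subspace theorem \cite[\S10]{Abh98}, the map $A_0\to R_0'$ is injective.

The function field of $\cD'$ is countable, and $R_0'$ has the cardinality of the continuum. So we can extend $b$ to an embedding $b:R_0'\to\CC$. Let $(A,t,\fY,\cL)$ and $X_\eta$ be attached to $A_0$ as in \S\S\ref{sec:families}--\ref{sec:alg}.

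\begin{theorem}\label{thm:period}
The surface $X_\eta$ has a level structure for which its period point extends to a morphism $\phi:\Spec A\to\cS^\Sigma$. This morphism induces an isomorphism $R\cong A$, which takes $(q)$ to $(t)$.
\end{theorem}

\begin{proof}
\emph{Step 1: the level structure.} The embedding $b$ gives a map $A\subset\kappa[[t]]\to\CC[[t]]$, and hence a Kulikov model over $\CC[[t]]$. Its special fibre has period $(G_b,\psi_b)$. By Theorem \ref{thm:FS}, Proposition \ref{prop:surfaces} and Lemmas \ref{lem:orbits} and \ref{lem:prim}, its nilpotent orbit is isomorphic to that of $b$, compatibly with the identifications with $\Lambda_n$.

A Hodge class in $\ker N$ is determined by its image in $\Lambda$, so this isomorphism takes $c_1(\cL)$ to $\pm h$. After composing it with $-1$ if necessary, it takes $c_1(\cL)$ to $h$. In particular, the polarisation of $X_\eta$ is primitive.

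The level structure of $b$ is stable under $\exp(N_b)$, so it gives a level structure on $X_\eta$ over $\CC(\!(t)\!)$. By Corollary \ref{cor:kummer}, the Galois groups of $\CC(\!(t)\!)$ and of $\Frac A$ have the same image. So the level structure is defined over $\Frac A$, and we get a point $\phi_\eta\in\mathrm{Sh}(\Frac A)$. Its monodromy is
\begin{equation}\label{eq:mon}
\exp(\chi_tN_b),
\end{equation}
where $\chi_t$ is the $\ell$-adic Kummer character of $t$. By (B4), the resulting $\CC[[t]]$-point of $\cS^\Sigma$ meets $\cD$ transversally at $b$.

\emph{Step 2: $\phi_\eta$ extends to $\Spec A$.} Let $\Gamma$ be the normalisation of the closure of the graph of $\phi_\eta$ in $\Spec A\times_W\cS^\Sigma$, and let $\Gamma_0\subset\Gamma$ be the divisor of $t$. The map $\Gamma\to\Spec A$ is proper and birational, so its closed fibre is connected. Hence $\Gamma_0$ is connected.

Let $\cO$ be the completed strict local ring of $\Gamma$ at a point $z\in\Gamma_0$. It is a normal domain in which $t$ is not a unit, so the monodromy \eqref{eq:mon} is ramified on $\Spec\cO$. Thus $z$ maps to a boundary stratum, with torus $T$ and cone $\sigma$, say.

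Let $v$ be the valuation of a height one prime of $\cO$. Evaluating \eqref{eq:mon} and (B3) on its inertia group gives
\[ v(t)N_b=\sum_iv(q^{\mu_i})N_i . \]
Here both sides are operators on one fibre of the local system, and the $N_i$ are linearly independent. So there is an element $\nu\in X_*(T)\otimes\Q$, independent of $v$, such that
\begin{equation}\label{eq:div}
\Div(q^\mu)=\langle\mu,\nu\rangle\Div(t)\quad\text{on }\Spec\cO,\qquad\text{for all }\mu\in X^*(T).
\end{equation}

The stratum is cut out by the $q^\mu$ with $\mu\in\sigma^\vee\setminus\sigma^\perp$. These vanish at $z$, so by \eqref{eq:div} they vanish wherever $t$ does. Thus every generisation of $z$ in $\Gamma_0$ maps to the same stratum as $z$. By connectedness, the whole of $\Gamma_0$ maps to one stratum, and by Step 1 it maps to $\cD$.

Now \eqref{eq:div} says that the pullback of $\cD$ to $\Gamma$ is locally a rational multiple of $\Gamma_0$. The multiple is constant by connectedness, and equals $1$ by the transversality in Step 1. So $\cO(\cD)$ is trivial on $\Gamma$, and the map $\Gamma_0\to\cD$ lifts to $\Xi_\cD$.

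The closed fibre of $\Gamma$ is proper over the residue field of $A$, and it is finite over the base change of $\cD$ to that field. By Proposition \ref{prop:integral}(2), it has dimension zero. Hence $\Gamma=\Spec A$ by Zariski's main theorem. We have obtained $\phi$, and $\phi^*\cD=\Div(t)$.

Consider the two maps from $\Spec R_0'$ to $\cD$, one through $\cD'$ and one through $\Spec A_0$ and $\phi$. They agree on $b$, which lies over the generic point, so they are equal. Hence $\phi$ induces a local homomorphism $R\to A$, and modulo $q$ we have inclusions
\[ R_0\subset A_0\subset R_0' . \]
In particular, $A_0$ is finite over $R_0$.

\emph{Step 3: $R_0=A_0$.} Let $b':A_0\to\CC$ be an embedding which agrees with $b$ on $R_0$. We claim that $b$ and $b'$ define the same point of $\cH$.

They give two complex base changes of our Kulikov model over $\kappa[[t]]$, with the same limit in $\cD(\CC)$. By (B4), there is an isomorphism $g$ between the two nilpotent orbits which respects the polarisations and the level structures. Extend both embeddings to an algebraic closure of $\kappa(\!(t)\!)$. This identifies both $\ell$-adic lattices with $H^2_\et(X_{\bar\eta},\Z_\ell(1))$. Under an isometry as in Lemma \ref{lem:prim}, the map $g$ becomes an element of $\sK_\ell$, and $N$ becomes a multiple of $N_X$. Since $U$ acts trivially on $\ker N_X$, it follows that $g$ is the identity on $(\ker N)/\ell^a$.

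The specialisation map from the \'etale cohomology of $Y_{\bar\kappa}$ is compatible with both embeddings. By Theorem \ref{thm:FS}, it presents $(\ker N)/\ell^a$ as an extension of $\Lambda_n/\ell^a$ by $G[\ell^a]$, and both of these groups are constant over $\kappa$.

So $g$ induces an isometry of $\Lambda_n$ which fixes $\bar h$ and is trivial modulo $\ell^a\ge3$. This isometry has finite order, because $\bar h^\perp$ is definite, and so it is the identity. Also, $g$ induces an isomorphism $G_b\cong G_{b'}$ which respects the trivialisations of the $\ell^a$-torsion. If $n>0$, it is therefore the identity of $\Gm$. If $n=0$, it shows that $b$ and $b'$ have the same image in $B$. Finally, $g$ matches $\psi_b$ with $\psi_{b'}$. This proves the claim.

By Galois theory, the local ring $\cO_{\cH_h,y}$ is contained in $A_0\cap\Frac R_0$. This intersection is $R_0$, by normality. So $R_0$ contains generators of the maximal ideal of $A_0$. Its residue field is separably closed and contains $\kappa(y)$, so it equals that of $A_0$. Therefore $R_0=A_0$.

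Thus $R\to A$ takes $q$ to a unit multiple of $t$, and is an isomorphism modulo $q$. Both rings are complete domains, so it is an isomorphism.
\end{proof}

\section{Main results}\label{sec:main}

We keep the notation of \S\ref{sec:period}. The point $x$ gives a local homomorphism $A\cong R\to\cO_K$ which does not kill $t$. By \S\ref{sec:alg}, the generic fibre of $\fY\widehat\otimes_A\cO_K$ is a K3 surface $X'$ over $K$.

\begin{proposition}\label{prop:same}
The surfaces $X$ and $X'$ are isomorphic over $K$.
\end{proposition}

\begin{proof}
Choose a Cohen ring $W_k$ of $k$ and a map $W_k\to\cO_K$ which induces the identity on $k$. Let $A'$ be the completed local ring of $\cS^\Sigma\otimes_WW_k$ at the $k$-point $\bar x$. It is flat over $R=A$, and $x$ gives a finite map $A'\to\cO_K$. The kernel of this map defines a maximal ideal $\fq$ of $A'[1/t]$, and $X'=X_\fq\otimes K$.

The scheme $\cS$ is smooth over $W$ at $x$, and $\Spec A'\to\cS^\Sigma$ is a regular morphism. So $\widehat{A'_\fq}$ is a power series ring over $\kappa(\fq)$ if $\mathrm{char}(K)=0$, and over a Cohen ring of $\kappa(\fq)$ otherwise.

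Let $V$ be $K[[s]]$ in the first case and a Cohen ring of $K$ in the second. Embed the coefficient ring in $V$, compatibly with $\kappa(\fq)\subset K$. Sending the variables to elements of the maximal ideal of $V$ gives lifts $A'_\fq\to V$ of the map to $K$. Each element of $S$ is non-zero on a dense open set of such choices. Since $S$ is countable, Baire's theorem gives a lift which kills no element of $S$. By Lemma \ref{lem:spec}, the surface $Z=X_S\otimes\Frac V$ has a smooth model over $V$ with special fibre $X'$.

On the other hand, this lift defines a $V$-point of $\cS$ which reduces to $x$. By Theorem \ref{thm:period}, its generic point is the period point of $Z$. As $\cM\to\cS$ is \'etale, the $V$-point lifts to a point of $\cM(V)$ which reduces to $X$. The period map is an open immersion in characteristic $0$, so the generic fibre of the corresponding family is $Z$. Thus $Z$ also has a smooth model with special fibre $X$.

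We conclude as in the theorem of Matsusaka and Mumford \cite{MM64}. Generators of the canonical bundles of the two models differ by a scalar. The birational maps between the models are defined at the generic points of the special fibres, so each generator is regular on the other model. The scalar is therefore a unit, and the birational maps are \'etale at those points. Hence $X$ and $X'$ are birational over $K$, and so they are isomorphic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The implication $(3)\Rightarrow(2)$ is trivial. The implication $(2)\Rightarrow(1)$ follows from the usual computation of nearby cycles; see \cite[\S2]{Mat15} for the case of algebraic spaces.

Assume (1), and let $\cO$ be the completion of the strict Henselisation $\cO_K^{\rm sh}$. By Proposition \ref{prop:same}, applied over $\cO$, the formal scheme $\fY\widehat\otimes_A\cO$ is a formal model of $X$. The image of $t$ has some valuation $e\ge1$. So the singularities of this model are \'etale locally $xy=\varpi^e$ and $xyz=\varpi^e$.

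Subdivide each edge of the dual complex into $e$ segments and each triangle into $e^2$ triangles, in the standard way; compare \cite{Fri83b}. The resulting toroidal modification is semistable. Its components are smooth, because those of $Y$ are. Its canonical bundle is the pullback of the log canonical bundle of $\fY$, and so is trivial.

By Lemma \ref{lem:alg}(2), this formal scheme is the completion of a model of $X$ over the excellent DVR $\cO_K^{\rm sh}$. That model is a Kulikov model, since this can be checked on the completion. Being of finite presentation, it descends to a Kulikov model over a finite unramified extension of $K$. This proves (3).

The last assertion follows because, by the local monodromy theorem, (1) holds over a finite separable extension of $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
A Kulikov model over an unramified extension makes the action unipotent for every $\ell$. Conversely, suppose that the action is unipotent for one $\ell$. If it is trivial we apply Theorem \ref{thm:old}, and otherwise we apply Theorem \ref{thm:main}.

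For the second part, each of the cohomological conditions says that inertia acts trivially on the associated Weil--Deligne representation. The character of this action of inertia is independent of $\ell$, including $\ell=p$. This is \cite{Och99} in mixed characteristic and \cite{CL18} in equicharacteristic.
\end{proof}

\begin{proof}[Proof of the Corollary]
A purely inseparable extension does not change the inertia action, which gives (1).

In (2), choose a prime power $\ell^a\ge3$ which divides $r$. The eigenvalues of inertia are roots of unity which are congruent to $1$ modulo $\ell^a$, so they equal $1$.

For (3), choose a polarisation of degree $2d$ and a prime $\ell\nmid2dp$ which is a primitive root modulo $p$. As $p-1>21$, the order of $\mathrm{GL}_{21}(\mathbb F_\ell)$ is prime to $p$. So wild inertia acts trivially on the primitive $\ell$-adic cohomology, and the action becomes unipotent over a tame extension. Assumption $(\star)$ persists over that extension, by base change and subdivision as above, so Theorem \ref{thm:all} applies.
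\end{proof}

\end{document}
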